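# Dynamic Weighted Edit Distance

Claude

*Autonomous unpublished manuscript*

## A (1+o(1))-Approximation with Subpolynomial Update Time

**Abstract.** The edit distance of two strings is the least cost of turning one into the other using character insertions, deletions, and substitutions. We consider its dynamic version, in which two strings of length at most $n$ undergo character edits. Under SETH, maintaining the exact distance requires almost linear update time. For unit costs, Kociumaka, Mukherjee, and Saha [FOCS'23] achieved $n^{o(1)}$ update time with approximation ratio $n^{o(1)}$. All known algorithms with a constant ratio need polynomial update time.

We maintain a $(1+o(1))$-approximation in $n^{o(1)}$ amortized expected time per update, after $n^{1+o(1)}$-time preprocessing, against an oblivious adversary. For weighted edit distance, the update time is $W\cdot n^{o(1)}$, where $W$ is the largest cost of an insertion or a deletion. This covers every metric weight function and every substitution matrix with a uniform gap cost. No bound on the distance is fixed in advance.

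The main ingredient is a *local* approximation scheme: in expectation, only $n^{o(1)}$ of its intermediate values depend on any given position of either string.

## 1 Introduction

The *edit distance* $\mathsf{ed}(X,Y)$ counts the insertions, deletions, and substitutions in a shortest transformation of a string $X$ into a string $Y$. In the *weighted* version [WF74], deleting $a$ costs $w(a,\varepsilon)$, inserting $b$ costs $w(\varepsilon,b)$, and replacing $a$ with $b$ costs $w(a,b)$. We write $\mathsf{ed}^w(X,Y)$ for the cost of the cheapest alignment. As usual, $w$ is *normalized*: $w(a,a)=0$, and all other costs are at least $1$. Both distances can be computed in quadratic time, and a polynomial improvement would refute the Strong Exponential Time Hypothesis (SETH) [BI18].

**Dynamic Edit Distance.** When the strings evolve, one would like to update the distance rather than recompute it.

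**Problem 1.1.** Given $n$ and oracle access to $w$, maintain $X,Y\in\Sigma^{\le n}$ under character edits, and report $\mathsf{ed}^w(X,Y)$, or an approximation of it, after each edit.

For unit costs, the exact distance $k$ can be maintained in $\tilde O(n)$ time [CKM20], and even in $\tilde O(k)$ time [GK25], per update. Boneh, Gorbachev, and Kociumaka [BGK25] studied arbitrary weights. For a fixed threshold $k$ and any $\gamma\in[0,1]$, they obtained $\tilde O(k^{3-\gamma})$-time updates after $\tilde O(nk^\gamma)$-time preprocessing, and they asked what is possible for small fractional weights. Their lower bounds rest on the APSP Hypothesis, which has since been refuted [AV26]. Exact algorithms are nevertheless bound to be slow: any input can be built with $2n$ insertions, so SETH excludes $n^{1-\Omega(1)}$ update time, starting from empty strings.

**Approximate Edit Distance.** For unit costs and a parameter $b$, Kociumaka, Mukherjee, and Saha [KMS23] maintain an $O(b\log_b n)$-approximation in $b^2(\log n)^{O(\log_b n)}$ amortized expected time. Both quantities can be made $n^{o(1)}$, and a recent account [HKNS26] lists this result as the state of the art. For weighted distances up to a fixed threshold $k$, Gorbachev [Gor26] maintains a $(1+\delta)$-approximation in $\tilde O(k/\sqrt\delta)$ time per update after $\tilde O(nk)$-time preprocessing.

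In the static unit-cost setting, a long line of work, including [AKO10, AN20, MR26], led to a $(1+\delta)$-approximation in $n^{1+o(1)}$ time for every fixed $\delta>0$ [OAI26]. Rerunning that algorithm every $\delta k$ updates, and using [GK25] while $k\le\sqrt n$, gives $n^{1/2+o(1)}$ update time. This leaves the following question.

> *Can a nearly exact estimate of edit distance be maintained in subpolynomial time per update?*

### Our Results

We answer this question positively. Call $w$ *gap-consistent* if, for all $a,b\in\Sigma$,
$$w(a,\varepsilon)=w(\varepsilon,a)=:\|a\| \qquad\text{and}\qquad \big|\|a\|-\|b\|\big|\le w(a,b).$$
Every metric is gap-consistent. So is every weight function with a single insertion and deletion cost, whatever its substitution costs. Throughout, $\delta:=(\log n)^{-1/40}$, and $n^{o(1)}$ in our bounds stands for $n^{O((\log\log n)^{-1/3})}$.

**Theorem 1.2.** *Let $w$ be normalized and gap-consistent, with $\|a\|\le W\le n^{O(1)}$ for all $a$. There is a randomized algorithm for Problem 1.1 that processes the initial strings and any fixed sequence of $t$ updates in $(n+tW)\cdot n^{o(1)}$ expected time. Each reported value lies between $\mathsf{ed}^w(X,Y)$ and $(1+O(\delta))\,\mathsf{ed}^w(X,Y)$ with probability $1-n^{-\omega(1)}$.*

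For unit costs, and whenever $W=n^{o(1)}$, the ratio tends to $1$ and the amortized update time is subpolynomial. The result is asymptotic, and we make no claim of practicality.

As in [BGK25], we derive the theorem from a data structure that stores only $X$. Let $\|X\|$ be the sum of $\|a\|$ over the characters of $X$. The *position* of a fragment is the weight $\|\cdot\|$ of the prefix preceding it. A *$k$-decomposition* of $Y$ splits $Y$ into *pieces*. Each piece is either a single character or a copy of a specified fragment of $X$ whose positions in $X$ and $Y$ differ by at most $k$.

**Theorem 1.3.** *Under the assumptions of Theorem 1.2, one can maintain $X\in\Sigma^{\le n}$ subject to character edits and the following queries. Given a power of two $k\in[1,n^{O(1)}]$ and a $k$-decomposition of $Y\in\Sigma^{\le n}$, return a value $\mathsf{est}_k\le k$ such that, with probability $1-n^{-\omega(1)}$,*
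$$\mathsf{est}_k\ge\min(\mathsf{ed}^w(X,Y),k),\qquad \mathsf{est}_k\le \mathsf{ed}^w(X,Y)+O(\delta k)\ \text{ if }\mathsf{ed}^w(X,Y)\le \tfrac{k}{128}.\tag{1}$$
*A fixed sequence of $t$ updates and of queries with $u_1,u_2,\dots$ pieces takes $(n+tW+\sum_i(u_i+1))\cdot n^{o(1)}$ expected time. These guarantees persist if some of the queries are skipped adaptively.*

**Relation to Earlier Techniques.** Storing information about $X$ against itself is an idea from [BCFN22, KMS23, BGK25]. Our coarse estimates use the tree distance and precision sampling of [AKO10]. Our refinement follows the outline of [OAI26], which is in turn related to [MR26]: predict a narrow band for the alignment, bound the mispredictions by telescoping, and run an online learner inside the band.

We cannot use [OAI26] as a black box. It computes each initial estimate separately, with a time bound roughly linear in the length of the fragment, and its analysis concerns a complete run. Our contribution is a scheme with the locality and sparsity properties of Proposition 3.1, and its use for dynamic strings. For this, we evaluate a noise-free refinement by multilevel Monte Carlo [Gil08], nested as in [EHJK21], with sampling probabilities tied to the scale of each subproblem. We prove everything we need apart from Bernstein's inequality.

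### Open Problems

Our update time is amortized, and the adversary is oblivious. Can either restriction be lifted? We also do not know whether the factor $W$ is necessary, or whether gap-consistency can be dropped for bounded weights. For unbounded weights, some assumption is needed even statically [Gor26]. We do not address the questions of [BGK25] about exact algorithms.

## 2 Preliminaries

We assume that $n$ is sufficiently large. We use a real RAM with exponentials and uniform random numbers, and we access $w$ in constant time. Let $M$ and $g$ be the largest powers of two not exceeding $(\log n)^{1/20}$ and $(\log\log n)^{1/3}$, respectively. Put
$$d=\lceil\log_{M/2}n\rceil,\qquad D=M^{g+50}.$$
Then $\log M=\Theta(g^3)$, $d=\Theta(g^{-3}\log n)$, $M^{19}\le d\le M^{20}$, and $\delta=\Theta(M^{-1/2})$. A *scale* is a number $2^i$ with $i\in\mathbb Z$.

### Walks

Lay out a string $Z$ on $[0,\|Z\|]$ so that each character $b$ occupies an interval of length $\|b\|$. A *walk* for a string $X'$ travels along the real line and consumes the characters of $X'$ in order. It has three kinds of actions:

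- *move* in either direction, paying the distance;
- *delete* the next character $a$ without moving, paying $\|a\|$;
- *match* the next character $a$ with a character $b$ of $Z$, crossing $b$ from left to right and paying $w(a,b)$.

Let $F_{X'}(p,q)$ be the least cost of a walk from $p$ to $q$. We call $e=(p,q)$ an *entry*, and $|e-e'|$ denotes the $\ell_1$-distance between entries.

**Lemma 2.1.**

1. *$F_{X'}$ is $1$-Lipschitz, and $F_{X'X''}(p,q)=\min_y\big(F_{X'}(p,y)+F_{X''}(y,q)\big)$.*
2. *$\big|q-p-\|X'\|\big|\le F_{X'}(p,q)\le\|X'\|+|q-p|$.*
3. *$F_X(0,\|Z\|)=\mathsf{ed}^w(X,Z)$, and one edit in $X$ or $Z$ changes this value by at most $2W$.*

*Proof.* Part 1 and the upper bound in part 2 are immediate. For the lower bound, consider the current position minus the consumed weight. Each action changes it by at most the cost of that action.

For part 3, define the *gain* of a match as $\|a\|+\|b\|-w(a,b)\le2\min(\|a\|,\|b\|)$. A walk from $0$ to $\|Z\|$ whose backward moves have total length $L$ costs $\|X\|+\|Z\|+2L$ minus its total gain. Alignments are the walks with $L=0$. In any walk, the matches that end to the right of all previously visited points form an alignment. Each other match reduces the distance to the rightmost visited point by $\|b\|$, and only backward moves increase this distance. The other matches therefore gain at most $2L$, so the alignment costs no more than the walk.

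Finally, removing a character $a$ lowers $\|X\|+\|Z\|$ by $\|a\|$ and lowers the best gain of an alignment by an amount in $[0,2\|a\|]$. A substitution is a deletion followed by an insertion. ∎

### Trees and Nets

A *tree over a string* is an ordered tree of degree at most $M$ and height $O(\log n)$ whose leaves are the characters. We identify a node $v$ with its fragment and write $\|v\|$, $\mathrm{pos}(v)$, and $F_v$ accordingly.

**Definition 2.2 (Net).** Given a tree over $Z$ and a scale $c$, put $\rho=c/D$. The net $N_c$ consists of:

- the boundaries between consecutive characters whose lowest common ancestor has weight above $\rho$;
- the points inside each character whose distance from its left end is a positive multiple of $\rho$;
- the points $-i\rho$ and $\|Z\|+i\rho$ for integers $i\ge0$.

**Lemma 2.3.** *Every real number is within $\rho$ of $N_c$. An interval of length $L$ contains at most $(1+L/c)D^2$ points of $N_c$, and they can be listed in $(1+L/c)D^{O(1)}$ time. Whether $y\in[0,\|Z\|]$ belongs to $N_c$ depends only on the characters meeting $[y-\rho,y+\rho]$ and on how the tree groups them.*

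*Proof.* Call a node *heavy* if its weight exceeds $\rho$. The heavy leaves and the maximal non-heavy nodes partition $Z$, and their endpoints belong to $N_c$. This gives the first claim. An interval of length $\rho$ meets at most two heavy nodes at each depth, so it contains $O(M\log n)$ net points, which a descent through the heavy nodes finds. For the last claim, the lowest common ancestor at a boundary $y$ is heavy if and only if its characters meeting $[y-\rho,y+\rho]$ weigh more than $\rho$. ∎

**Fact 2.4 (Bernstein's inequality; see [BLM13]).** *Let $Q$ be a sum of independent mean-zero variables, each of absolute value at most $b$, with total variance $s^2$. Then $\Pr[|Q|>x]\le2\exp(-x^2/(2s^2+2bx/3))$, and $(\mathbb E|Q|^\kappa)^{1/\kappa}=O(s\sqrt\kappa+b\kappa)$ for all $\kappa\ge1$.*

## 3 $Wn^{o(1)}$-Time Updates after $n^{1+o(1)}$-Time Preprocessing

Fix a tree over $X$ with all leaves at depth $d$, and give its nodes independent random numbers. Fix also a string $Z$ and a tree over it, which defines the nets. Unless stated otherwise, *nodes* are nodes of the tree over $X$. The following proposition is outlined in Section 4 and proved in Appendix B.

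**Proposition 3.1 (Local Approximation Scheme).** *There are a number $\Gamma=n^{O(1/g)}$, with $\Gamma\ge D$, and an acyclic system of recursively defined values, called* gates. *A gate is specified by a node $v$, a scale $c<D\|v\|$, a point $p\in N_c$, and one of $D^{O(1)}$ indices. Evaluating it takes $D^{O(1)}$ time, excluding its calls to other gates. For each scale $k$, a value $\mathsf{est}_k$ is computed in the same manner, and the following properties hold.*

- ***Accuracy.*** *With probability $1-n^{-\omega(1)}$, the value $\mathsf{est}_k\le k$ satisfies (1) for $Y=Z$.*
- ***Locality.*** *Call $[p-\Gamma c,\,p+\|v\|+\Gamma c]$ the* window *of a gate. The value of the gate is determined by $c$, the index, the subtree of $v$ with its random numbers, and the following data, positioned relative to $p$: the characters of $Z$ contained in the window and, for each scale $c'\le\Gamma c$, the points of $N_{c'}$ that lie more than $c'$ inside the window.*
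- ***Sparsity.*** *Each node $v$ has a set of* $k$-active *scales $c\in[k/n^{O(1)},\Gamma k]$, determined by the random numbers on the path from the root to $v$, with*
$$\mathbb E\Big[\sum_{c\ k\text{-active at }v}k/c\Big]\le\Gamma.$$
*Along every chain of calls from $\mathsf{est}_k$, all scales are $k$-active, and $p-\mathrm{pos}(v)$ starts at $0$ and changes by at most $\Gamma k/2$ in total. This remains true for the calls of a chain in which $Z$ is exchanged midway.*

A gate is *$k$-relevant* if its scale is $k$-active and $|p-\mathrm{pos}(v)|\le\Gamma k$. Few relevant gates can see any particular place in $Z$.

**Lemma 3.2.** *Let $k\ge1$. Each node has $\Gamma^{O(1)}$ $k$-relevant gates in expectation. Moreover, let $I$ be an interval, and for each node $v$ within distance $2\Gamma^2k$ of $I$, fix an interval $I_v$ of length at most $|I|$. In expectation, these nodes have $(1+|I|)\Gamma^{O(1)}$ $k$-relevant gates whose windows meet the respective $I_v$.*

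*Proof.* By Lemma 2.3, an active scale $c\le\Gamma k$ contributes $\Gamma^{O(1)}k/c$ relevant gates, so sparsity gives the first claim.

If a window meets $I_v$, then $p$ lies in a fixed interval of length at most $|I|+\|v\|+2\Gamma c$. As $c<D\|v\|$, this leaves $\Gamma^{O(1)}(|I|+\|v\|)/c$ gates. The expected count at $v$ is thus at most
$$\Gamma^{O(1)}\big(\min(1,|I|/k)+\min(1,\|v\|/k)\big).$$
At each depth, all but two of the nodes in question lie inside an interval of length $L=|I|+4\Gamma^2k$. Each has weight at least $1$, so there are at most $L+2$ of them. The first terms therefore sum to $O(\Gamma^2|I|)$, and the second terms sum to at most $2+L/k$. ∎

Any relevant gate whose window meets $I$ has its node within distance $2\Gamma^2k$ of $I$. Hence the choice $I_v=I$ counts all such gates.

*Proof of Theorem 1.3.* We treat a substitution as two updates and restart from scratch after every $n-1$ updates.

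**Tree.** Put $b=M/2$. Build the tree over $X$ by grouping up to $b$ consecutive nodes, $d$ times. An update inserts or removes a leaf, and empty nodes are discarded.

When a node of height $h\ge1$ has received $b^h$ insertions since its creation, it has at most $2b^h$ leaves. We replace the highest such node by at most two fresh subtrees of height $h$, with at most $b^h$ leaves each and with fresh random numbers. This never happens to the root. A node gains at most $b$ children during its life, so all degrees stay at most $M$. The shape of the tree depends only on the updates.

Each update *stamps* with the current time the inserted leaf, the neighbors of the edit, and all rebuilt leaves. Over $t$ updates, $O(dt)$ leaves are stamped. Every node stores its weight and the latest stamp below it.

**Queries.** For each copied piece of $Y$, prune the tree over $X$ to the source fragment. This creates $O(d)$ new nodes and shares the rest. Join all pieces by a balanced binary tree, and evaluate $\mathsf{est}_k$ for $Z=Y$ by recursion with memoization. There are three kinds of gates.

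1. *The window lies inside a copied piece.* By locality and Lemma 2.3, the gate equals its translate in the instance $Z=X$. We evaluate that gate instead. The translation is by at most $k$, so all gates reached there are $k$-relevant.
2. *The window lies inside a single-character piece or outside $[0,\|Y\|]$.* Here the nets are arithmetic progressions with a common origin, so the gate equals a gate of the instance $Z=\varepsilon$. We evaluate that gate instead. In this instance, locality lets us reduce $p$ modulo the largest scale not exceeding $\Gamma c$. Hence each node has $\Gamma^{O(1)}$ distinct gates at $k$-active scales, in expectation.
3. *The window contains an endpoint of a piece.* We evaluate the gate from its definition. By Lemma 3.2, a query with $u$ pieces has $(u+1)\Gamma^{O(1)}$ such gates in expectation.

**Cache.** The gates for $Z=X$ and $Z=\varepsilon$ are cached across queries. For $Z=X$, we name a point $p$ by its offset from the start of the leaf containing it, or from the nearer end of $X$ if there is no such leaf. A cached value is used only if no leaf below $v$, and (for $Z=X$) no leaf meeting the window, has been stamped since it was computed. This test takes polylogarithmic time. By locality and Lemma 2.3, a value that passes it is current. Thus the answers do not depend on the cache, and (1) follows from accuracy.

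**Running Time.** It remains to count the evaluations of cached gates. Fix one of the $O(\log n)$ thresholds $k$. Charge an evaluation to the most recent moment at which the gate was invalidated or became $k$-relevant. The gate is relevant just after that moment, and it charges that moment at most once.

The initialization is charged $n\Gamma^{O(1)}$ in expectation. Now consider an update that stamps $s$ leaves. Let $I$ be the interval they occupy, extended by $W$ on both sides, so that $|I|\le(s+2)W$. A gate can charge this update for three reasons.

- Its node has a stamped leaf. There are at most $(d+1)s$ such nodes, each with $\Gamma^{O(1)}$ gates in expectation. This is the only possible reason for $Z=\varepsilon$.
- Its window meets $I$. This case includes the gates created by changes in the nets.
- The value $p-\mathrm{pos}(v)$ has just entered $[-\Gamma k,\Gamma k]$. Then the edit lies between $\mathrm{pos}(v)$ and $p$. So $v$ is within $\Gamma k$ of $I$, and $p$ is within $W$ of one of the two points $\mathrm{pos}(v)\pm\Gamma k$.

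Lemma 3.2 bounds the expected total by $(s+1)W\Gamma^{O(1)}$, and these bounds sum to $tW\Gamma^{O(1)}$. None of the counts depends on which queries are actually performed. ∎

To solve Problem 1.1, we must produce the decompositions. The following lemma is proved in Appendix A.

**Lemma 3.3.** *After $\tilde O(n)$-time preprocessing, one can maintain $X$ and $Y$ in $\tilde O(1)$ time per edit and support the following query. Given $k\ge1$, return a $k$-decomposition of $Y$ or correctly report that $\mathsf{ed}^w(X,Y)>k$. The query time and the number of pieces are $\tilde O(\min(k,n))$ in expectation.*

*Proof of Theorem 1.2.* We combine Lemma 3.3 and Theorem 1.3, using independent randomness, and we restart after every $n$ updates. We put $\mathsf{est}_k=k$ when no decomposition is returned, and we only use thresholds $k=O(nW)$. With probability $1-n^{-\omega(1)}$, (1) holds for all times and thresholds between two restarts. The worst-case running time is polynomial, so the opposite event is negligible also for the expected time.

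To *recompute*, find the least $k\in\{1,2,4,\dots\}$ with $\mathsf{est}_k<k$. Then $\mathsf{ed}^w(X,Y)<k$. If $k=1$, the distance is $0$, and we set $z=0$. Otherwise, $\mathsf{est}_{k/2}=k/2$ implies that the distance exceeds $k/256$. Hence $z=\mathsf{est}_{128k}$ is a $(1+O(\delta))$-approximation from above. The initial recomputation takes $n^{1+o(1)}$ expected time.

Let $\nu(i)$ be the largest power of two dividing $i$. After the $i$-th update, we recompute if $W\nu(i)\ge\delta z$, and in any case we report $(1+4\delta)z$. At most $2\delta z/W$ consecutive updates pass without recomputation. By Lemma 2.1, they change the distance by at most $4\delta z$, so the reports are correct.

If we recompute at time $i$, the distance is at most $(1+4\delta)z+2W=O(W\nu(i)/\delta)$. All queries thus belong to a fixed schedule, which at time $i$ contains the thresholds $k=O(W\nu(i)/\delta)$. Since $\sum_{i\le t}\nu(i)=O(t\log n)$, these queries have $tWn^{o(1)}$ pieces in expectation. Theorem 1.3 completes the proof. ∎

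## 4 Local Approximation Scheme: Technical Overview

A gate at scale $c$ estimates a cost $F_v(p,q)$ of magnitude up to $c$. Sparsity lets it inspect a child at scale $c'$ only with probability about $c'/c$. So only a few of the $M$ children can be inspected at the natural scale $c/M$. There are two sources of slack. We may lose a factor $M^{o(1)}$ at every level, and we may inspect all children at $o(d)$ steps of every chain of calls.

We start with a *seed*, a coarse approximation of all the functions $F_v$, and improve it in $O(g)$ passes. Each pass is first defined without any sampling, as a recursion with $T=o(d)$ rounds. In a given round, a node may use its children's values from earlier rounds freely. Their values from the current round enter only through a sum with one term per child, because sums can be sampled.

The seed predicts where an optimal walk crosses the boundaries between the children. For all but an $O(1/M)$ fraction of the nodes, weighted by scale, the walk stays in a narrow band around this prediction, unless the seed is already accurate there. An online learner chooses a walk within the band. Summed over all rounds, its loss is only $O(c/M)$ per level. The average error per round is therefore $O(dc/(MT))$, which is small even for $T=d/\sqrt M$.

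Finally, we sample the sums. Independent estimates from $M^{o(1)}$ samples would be far too noisy over $d$ levels. We instead keep estimates at increasing accuracy levels $j$. Level $j$ reads all children at level $j-1$ and samples only the corrections. The error grows by a constant factor per tree level, but shrinks by a superconstant factor per accuracy level. Hence $o(d)$ accuracy levels suffice.

## A Deferred Proof from Section 3

*Proof of Lemma 3.3.* We use randomized recompression [Jeż16, GKKŁS18].

**Parsing.** The level-$0$ *blocks* are the characters. From an even level, we obtain the next one by merging each maximal run of equally named blocks. At an odd level, every name receives a fresh random bit, and we merge each adjacent pair with bits $(0,1)$. A new block is named after its parts, using one dictionary for both strings. Adjacent names at odd levels differ, so a boundary survives such a level with probability $3/4$. After $O(\log n)$ levels, $Y$ has $O(1)$ blocks in expectation.

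Whether a boundary survives a level depends only on the two adjacent names. Consider two occurrences of the same string, and call a block *common* if it appears at the same place inside both. The common blocks of a level are contiguous, and passing to the next level creates at most one additional non-common block at each end. So all but $O(h)$ of the level-$h$ blocks meeting an occurrence are common.

In particular, an edit changes $O(h+1)$ blocks at level $h$. We store each level in a balanced search tree. For each level and name, we also store the maximal runs of that name in $X$, ordered by position and augmented with their maximum length. An edit takes $\tilde O(1)$ time.

**Query.** An *item* is a sequence of $e\ge1$ consecutive equally named blocks of $Y$ at one level. Let $y$ be its position. In $\tilde O(1)$ time, we test whether $X$ has such a sequence starting in $[y-k,y+k]$. It suffices to inspect the longest run of that name starting in this interval and the run, if any, that straddles $y-k$.

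We start with the top-level blocks of $Y$. An item that passes the test becomes a piece. An item that fails is halved if $e>1$. Otherwise, it is replaced by its parts, which form at most two items, or, at level $0$, it becomes a single-character piece.

Suppose that $\mathsf{ed}^w(X,Y)\le k$. Then $Y$ consists of at most $k$ edited characters and at most $k+1$ exactly matched fragments. By Lemma 2.1, each fragment is displaced by at most $k$. An item made of common blocks of one fragment passes the test. Every failing item thus contains one of $O(k\log n)$ blocks or fragment boundaries at its level. The items of one level are nested to depth $O(\log n)$, so there are $O(k\log^3n)$ failures. If this bound is exceeded, we report that the distance is above $k$. In any case, there are only $\tilde O(n)$ items. ∎

## B Local Approximation Scheme

This appendix proves Proposition 3.1. We use the additional parameters
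$$R=M^{17},\qquad T=\lceil d/\sqrt M\rceil,\qquad S=2^{g^2},\qquad P=3g+64.$$

### B.1 Seeds

For $e=(p,q)$, put $\Delta_v(e)=q-p-\|v\|$. A *cell* of $(v,c)$ is an entry $e\in N_c^2$ with $|\Delta_v(e)|\le c$. If $F_v(e)\le c/2$, then rounding $e$ to $N_c^2$ gives a cell within distance $2c/D$.

The pair $(v,c)$ is *terminal* if $v$ is a leaf or $\|v\|\le c/D$.

**Lemma B.1.** *For a terminal pair and any entry $e$, one can compute in $D^{O(1)}$ time a value $\varphi_{v,c}(e)$ with $\min(F_v(e),c)\le\varphi_{v,c}(e)\le\min(F_v(e)+2c/D,\,c)$.*

*Proof.* If $\|v\|\le c/D$, take $\min(c,\|v\|+|q-p|)$ and apply Lemma 2.1. For a heavier leaf, also try matching it with each of the $O(D)$ characters of weight above $c/D$ whose ends are within $c$ of $p$ and $q$, respectively. Any other walk with a match either costs more than $c$ or uses a character of weight at most $c/D$. Replacing the latter match by a deletion and a move adds at most $2c/D$. ∎

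**Definition B.2 (Seed).** A *seed* assigns a value $z(v,c,e)\in[0,c]$ to each cell $e$ of each pair $(v,c)$. Its *envelopes* are the $1$-Lipschitz functions
$$\sigma_{v,c}(e)=\min\Big(Dc,\ \min_{c',e'}\big(z(v,c',e')+|e-e'|\big)\Big),$$
where $c'\in[c/D,Dc]$ is a scale and $e'$ is a cell of $(v,c')$ with $z(v,c',e')<c'$.

The seed is *sound* at $v$ if always $z(v,c,e)\ge\min(F_v(e),c)$. This implies $\sigma_{v,c}\ge\min(F_v,Dc)$. It is *$A$-accurate* at $v$ if it is sound there and $\sigma_{v,c}(e)\le AF_v(e)+2c/D$ for all scales $c$ and entries $e$ with $F_v(e)\le c$.

**Lemma B.3.** *Let $\beta\ge1$, $\gamma\ge0$, and $0<\alpha\le D/2$ satisfy $2\beta/\alpha+\gamma<1$. Suppose that $z$ is sound at $v$, and that $z(v,c,e)\le\beta F_v(e)+\gamma c$ for all scales and cells with $F_v(e)\le2c/\alpha$. Then $z$ is $(\beta+2\alpha\gamma')$-accurate at $v$, where $\gamma'=\gamma+(2\beta+2)/D\le2$.*

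*Proof.* Given $e$ with $F_v(e)\le c$, let $c'$ be the least scale that is at least $\max(c/D,\alpha F_v(e))$. Then $c'\le Dc$ and $c'\le c/D+2\alpha F_v(e)$. Round $e$ to a cell $e'$ of $(v,c')$. We have $F_v(e')\le2c'/\alpha$, so $z(v,c',e')<c'$. Therefore $\sigma_{v,c}(e)\le\beta F_v(e)+\gamma'c'$. ∎

Consider a cell $e=(p,q)$ of a non-terminal pair $(v,c)$. Let $v_1,\dots,v_m$ be the children of $v$, and put $o_i=\|v_1\|+\dots+\|v_i\|$. A *route* is a sequence $\pi=(\pi_0,\dots,\pi_m)$ of points of $N_c$ with
$$\pi_0=p,\qquad \pi_m=q,\qquad |\pi_i-p-o_i|\le c.$$
Its $i$-th *leg* is $(\pi_{i-1},\pi_i)$, and its *seed length* is $\sum_i\sigma_{v_i,c}(\pi_{i-1},\pi_i)$. Let $G_i(y)$ be the least seed length of the first $i$ legs of a route with $\pi_i=y$, and put $G=G_m(q)$. Each $G_i$ is $1$-Lipschitz on its domain.

A *checkpoint* is a node whose height is divisible by $R$. All our seeds obey two rules:

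- at terminal pairs, $z=\varphi$;
- at non-terminal pairs whose node is not a checkpoint, $z=\min(c,G)$.

Thus, we only need to specify a seed at the non-terminal pairs of checkpoints. We always apply Lemma B.3 with $\gamma\ge2/D$, so terminal pairs satisfy its hypothesis.

**Lemma B.4.** *If a seed is $A$-accurate at all checkpoints, where $1\le A\le M^{g+21}$, then it is $2A$-accurate at all nodes.*

*Proof.* Suppose that $v$ is not a checkpoint and that its children are $A'$-accurate, with $1\le A'\le2A$. Soundness at $v$ follows from Lemma 2.1. For a cell with $F_v(e)\le c/(4A')$, split an optimal walk among the children and round the split points to $N_c$. By Lemma 2.1, this gives a route, and its seed length is at most $A'F_v(e)+4Mc/D$. Lemma B.3, with $(\alpha,\beta,\gamma)=(8A',A',4M/D)$, yields accuracy $A'(1+O(M^{-29}))$. There are fewer than $R=M^{17}$ such steps above a checkpoint. ∎

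### B.2 The Initial Seed

Here we consider only nodes whose height is divisible by $g$. These include the checkpoints. In this subsection, $v_1,\dots,v_m$ are the descendants of $v$ located $g$ levels below it, and $o_i$ refers to them. Thus $m\le B:=M^g$.

Following [AKO10], define $\tau_v(p)=F_v(p,p+\|v\|)$ at leaves, and otherwise
$$\tau_v(p)=\min_{p'\in\mathbb R}\Big(2|p-p'|+\sum_i\tau_{v_i}(p'+o_{i-1})\Big).$$
These functions are $2$-Lipschitz. At height $jg$, for all $p$ and $q$,
$$F_v(p,p+\|v\|)\le\tau_v(p)\le\min\big(2\|v\|,\ (2+2Bj)F_v(p,q)\big).\tag{2}$$
All three bounds follow by induction from Lemma 2.1. For the last one, take $p'=p$. An optimal walk starts $v_i$ within $F_v(p,q)$ of $p+o_{i-1}$, so each summand loses at most $2F_v(p,q)$.

We estimate $\tau_v$ as follows. Put $\eta=1/(100d)$ and $S_0=\log^5n$, and give each node $x$ a uniform number $\xi^0_x\in(0,1)$. At terminal pairs, let $\tilde\tau_{v,c}(p)=\varphi_{v,c}(p,p+\|v\|)-2c/D$. At other pairs, for $p'\in N_c$, define
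$$m_i=\max\Big(0,\max_{c'\in[c/D,\,c]}\tilde\tau_{v_i,c'}(p'+o_{i-1})\Big),\qquad H(v,c,p')=\sum_{i:\ m_i\ge\xi^0_{v_i}c/S_0}\max(m_i,c/S_0),$$
$$\tilde\tau_{v,c}(p)=(1-\eta)\min\Big(c,\min_{p'\in N_c}\big(2|p-p'|+H(v,c,p')\big)\Big)-2\eta c.$$
Since $\tilde\tau_{v_i,c'}\le c'$, computing $H$ requires only the scales $c'$ with $\xi^0_{v_i}\le S_0c'/c$.

The values $m_i$ are independent of the numbers $\xi^0_{v_1},\dots,\xi^0_{v_m}$. Given them, the contribution of $i$ to $H$ has mean $m_i$, and it is either constant or lies in $\{0,c/S_0\}$. By Fact 2.4, with probability $1-2e^{-\Omega(\eta^2S_0)}=1-n^{-\omega(1)}$,
$$\Big|H(v,c,p')-\sum_im_i\Big|\le\eta\Big(c+\sum_im_i\Big).\tag{3}$$

The initial seed $z^1$ has the following values at checkpoints. If $\tilde\tau_{v,c}(p)\le c/4$ and $|\Delta_v(e)|\le c/4$, then $z^1(v,c,e)=3c/4$. Otherwise, $z^1(v,c,e)=c$.

**Lemma B.5.** *If (3) always holds, then $z^1$ is $M^{g+21}$-accurate at all checkpoints.*

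*Proof.* We show by induction that, at height $jg$,
$$(1-10\eta j)\min(\tau_v,c)-4\eta c\le\tilde\tau_{v,c}\le\tau_v.\tag{4}$$
At terminal pairs, this follows from Lemma B.1 and from $0\le\tau_v\le2\|v\|$.

For the upper bound, round the minimizer $p'$ for $\tau_v(p)$ to $N_c$. This loses at most $(2B+2)c/D\le\eta c$. By (3) and induction, the inner minimum is at most $(1+\eta)(\tau_v(p)+\eta c)+\eta c$, which suffices.

For the lower bound, put $a=1-10\eta(j-1)$ and $\tau_i=\tau_{v_i}(p'+o_{i-1})$. The least allowed scale $c'\ge\min(\tau_i,c)$ shows that $m_i\ge(a-8\eta)\min(\tau_i,c)-c/D$. By (3), we get $H\ge(a-9\eta)\min(\sum_i\tau_i,c)-2\eta c$, and (4) follows.

If $z^1(v,c,e)=3c/4$, then (4) gives $\tau_v(p)\le c/2$, so (2) gives $F_v(e)\le3c/4$. Thus the seed is sound. Conversely, $F_v(e)\le c/(16Bd)$ implies $z^1(v,c,e)=3c/4$. Lemma B.3, with $(\alpha,\beta,\gamma)=(32Bd,1,3/4)$, gives accuracy $O(Bd)\le M^{g+21}$. ∎

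### B.3 Refinement without Sampling

Fix a seed. For each cell and each *round* $t\in\{0,\dots,T\}$, we define a value $V_t(v,c,e)$. We always have $V_0=c$. At terminal pairs, $V_t=\varphi$ for $t\ge1$. Now consider a cell $e=(p,q)$ of a non-terminal pair $(v,c)$, where $v$ has children $v_1,\dots,v_m$.

**Child Tables.** For a set $\mathcal C$ of scales in $[c/D,Dc/2]$ and an entry $f$, let
$$U^{\mathcal C}_{t}(v_i,f)=\min\Big(\sigma_{v_i,c}(f),\ \min_{c',e'}\big(V_t(v_i,c',e')+|f-e'|\big)\Big),$$
where $c'\in\mathcal C$ and $e'$ is a cell of $(v_i,c')$ with $\sigma_{v_i,c}(e')\le c'$. This function is $1$-Lipschitz in $f$, and it equals $\sigma_{v_i,c}$ for $t=0$. For a route $\pi$, let $\ell^*_t(\pi)$ be the sum of these values over its legs, with $\mathcal C$ consisting of all scales in $[c/D,Dc/2]$.

**The Band.** Suppose that $G>|\Delta_v(e)|$, and put $\lambda=\Delta_v(e)/G$. Define a route $y$ by letting $y_i$, for $0<i<m$, be the leftmost minimizer of $|r_i|$ on the domain of $G_i$, where
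$$r_i(x)=x-p-o_i-\lambda G_i(x).$$
This route predicts that the walk drifts in proportion to the cost it pays. If the seed length of $y$ is at most $c$, then the *band* consists of the routes with $|\pi_i-y_i|\le c/M^6$ for all $i$. In all other cases, the cell has no band.

When the band exists, put
$$a_i=\max\Big(\frac{c}{4M},\ \sigma_{v_i,c}(y_{i-1},y_i)\Big),\qquad \ell_t(\pi)=\sum_iU_t^{\mathcal C_i}\big(v_i,(\pi_{i-1},\pi_i)\big),$$
where $\mathcal C_i$ consists of the scales in $[a_i,32a_i]$. Note that $a_i\le c$ and $\sum_ia_i\le2c$. On the band, each $\ell_t$ takes values in $[0,2c]$ and varies by at most $4c/M^5$. The band and the numbers $a_i$ depend only on the seed.

**The Recursion.** Put $\zeta=M^4/(8c)$ and $K_t=\ell_1+\dots+\ell_t+(\ell_0-\ell_t)/M$. Let $\mu_t$ be the distribution on the band proportional to $\exp(-\zeta(K_{t-1}+\ell_{t-1}))$. Define
$$V_t(v,c,e)=\min\Big(V_{t-1}(v,c,e),\ \ \min_\pi\ell^*_{t-1}(\pi),\ \ \mathbb E_{\pi\sim\mu_t}\,\ell_t(\pi)\Big),\tag{5}$$
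omitting the last term if there is no band.

The values $V_t$, and hence $\ell_t$ and $\ell_t^*$, are non-increasing in $t$. If the seed is sound, then
$$V_t\ge\min(F_v,c)\qquad\text{and}\qquad \ell_t,\ell^*_t\ge\min(F_v(e),Dc).\tag{6}$$
Indeed, the condition $\sigma_{v_i,c}(e')\le c'<Dc$ implies $F_{v_i}(e')\le c'$. By induction, $V_t(v_i,c',e')\ge F_{v_i}(e')$, and Lemma 2.1 gives (6).

The rule for $\mu_t$ is optimistic exponential weighting [RS13], with a correction term in the spirit of [SL14]. Its total regret does not grow with $T$.

**Lemma B.6.** *Every route $\pi$ in the band satisfies $\sum_{t=1}^T\mathbb E_{\mu_t}\ell_t\le\sum_{t=1}^T\ell_t(\pi)+3c/M$.*

*Proof.* Let $\Phi_t$ be the sum of $e^{-\zeta K_t}$ over the band, and put $f=\ell_{t-1}-\ell_t\ge0$. Then
$$\frac{\Phi_t}{\Phi_{t-1}}=\frac{\mathbb E_{\mu_t}e^{\zeta(1-1/M)f}}{\mathbb E_{\mu_t}e^{\zeta\ell_{t-1}}}.$$
The function $f$ varies by at most $8c/M^5$, so $x=\zeta(f-\min f)$ lies in $[0,1/M]$. In this range, $e^{(1-1/M)x}\le1+x$. The numerator is therefore at most $e^{\zeta\min f}(1+\mathbb Ex)\le e^{\zeta\mathbb Ef}$. By Jensen's inequality, the denominator is at least $e^{\zeta\mathbb E\ell_{t-1}}$. Hence $\Phi_t/\Phi_{t-1}\le e^{-\zeta\mathbb E_{\mu_t}\ell_t}$.

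Now $\Phi_T\ge e^{-\zeta K_T(\pi)}$, and $\ln\Phi_0=O(M\log D)\le M^2$. The regret is thus at most $\ell_0(\pi)/M+M^2/\zeta\le3c/M$. ∎

**Lemma B.7.** *Suppose that the seed is $A$-accurate at all nodes, where $1\le A\le2M^{g+21}$. Every cell with $F_v(e)\le c/(32A)$ satisfies $V_T(v,c,e)\le F_v(e)+O(c/\sqrt M)$.*

*Proof.* **Step 1: Following an optimal walk.** We assign entries $e_u$ and scales $c_u$ to descendants $u$ of $v$, starting with $e_v=e$ and $c_v=c$. Abbreviate $F_u=F_u(e_u)$ and $\Delta_u=\Delta_u(e_u)$. If $(u,c_u)$ is terminal, we stop and call $u$ terminal. Otherwise, we split an optimal walk for $e_u$ into entries $e_x$ for the children $x$ of $u$. Put $s_x=\sigma_{x,c_u}(e_x)$, and let $c_x$ be the least scale that is at least $\max(c_u/(4M),8s_x)$.

Inductively, $F_u\le c_u/8$. Accuracy gives $s_x\le AF_x+2c_u/D<Dc_u$, so
$$|\Delta_x|\le F_x\le s_x\le c_x/8,\qquad c_x\le\frac{c_u}{2M}+16AF_x\le \frac{Dc_u}2.$$
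Since $16AF_v\le c/2$, the scales at each depth sum to at most $c$.

Let $\tilde e_u$ be the rounding of $e_u$ to a cell of $(u,c_u)$. For non-terminal $u$, rounding the split points likewise gives a route $\pi^u$ for this cell. Every child satisfies $\sigma_{x,c_u}(\tilde e_x)\le c_x$. Hence, whenever $c_x\in\mathcal C$, the leg $f$ of $\pi^u$ belonging to $x$ satisfies
$$U^{\mathcal C}_t(x,f)\le V_t(x,c_x,\tilde e_x)+2(c_u+c_x)/D.\tag{7}$$

**Step 2: Losses.** Put $Q_u=\sum_{t=1}^TV_t(u,c_u,\tilde e_u)$. For non-terminal $u$, define
$$\mathrm{loss}_u=Q_u-\sum_x\big(Q_x+2T(c_u+c_x)/D\big).$$
Terminal nodes satisfy $Q_u\le T(F_u+4c_u/D)$, and their values $F_u$ sum to $F_v$. Therefore,
$$V_T(v,c,e)\le\frac{Q_v}T\le F_v+O\Big(\frac{Mdc}D\Big)+\frac1T\sum_u\mathrm{loss}_u.$$
It remains to prove that $\sum_u\mathrm{loss}_u=O(dc/M)$.

At the cell $\tilde e_u$, we have $V_1\le\min(c_u,\ell^*_0(\pi^u))$ and $V_t\le\ell^*_{t-1}(\pi^u)$. By (6), also $\ell^*_T(\pi^u)\ge|\Delta_u(\tilde e_u)|$. Summing over $t$ and using (7) yields
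$$\mathrm{loss}_u\le\min\big(c_u,\ \ell^*_0(\pi^u)-|\Delta_u(\tilde e_u)|\big).\tag{8}$$

**Step 3: Most nodes are regular.** Call $u\ne v$ *ordinary* if it is neither terminal nor a checkpoint. Let $G$ refer to the cell $\tilde e_u$ of such a node. Then
$$s_u\le G+2c_u/D\le\sum_xs_x+4Mc_u/D.\tag{9}$$
If $G<c_u$, the first inequality holds because $G$ is a seed value used by the envelope that defines $s_u$. Otherwise, it follows from $s_u\le c_u/8$. The route $\pi^u$ gives the second inequality.

For each $x\ne v$, consider the vector $\mathbf v_x=(s_x,\Delta_x)$ and the potential $\Psi_x=s_x+|\mathbf v_x|_2\in[0,3s_x]$. For ordinary $u$, put
$$\mathrm{gap}_u=\sum_xs_x-s_u,\qquad\mathrm{bend}_u=\sum_x|\mathbf v_x|_2-\Big|\sum_x\mathbf v_x\Big|_2\ge0.$$
We have $\sum_x\mathbf v_x=(s_u+\mathrm{gap}_u,\Delta_u)$. The norm of this vector is at least $|\mathbf v_u|_2+\min(0,\mathrm{gap}_u)$. By (9), $\mathrm{gap}_u\ge-4Mc_u/D$, and so
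$$|\mathrm{gap}_u|+\mathrm{bend}_u\le\sum_x\Psi_x-\Psi_u+12Mc_u/D.$$

Sum this over the ordinary nodes. The potentials telescope, leaving positive terms only at checkpoints and terminal nodes. Each of the at most $d/R+1$ checkpoint levels contributes at most $c$. The terminal nodes contribute $3AF_v+O(Mdc/D)=O(c)$. Hence
$$\sum_{u\text{ ordinary}}(|\mathrm{gap}_u|+\mathrm{bend}_u)=O(dc/R).$$

Call $u$ *regular* if it is ordinary and $|\mathrm{gap}_u|+\mathrm{bend}_u\le c_u/M^{16}$. The scales of all other non-terminal nodes sum to $O(M^{16}dc/R)=O(dc/M)$. By (8), so do their losses. It now suffices to show that $\mathrm{loss}_u\le3c_u/M$ for regular $u$.

**Step 4: Regular nodes.** Fix a regular node $u$. Write $\pi=\pi^u$ and $\tilde\Delta=\Delta_u(\tilde e_u)$. Let $(\bar s_i,\bar\Delta_i)$ be the sum of the vectors of the first $i$ children. We claim that
$$G_i(\pi_i)=\bar s_i\pm O(c_u/M^{16})\qquad\text{for }1\le i\le m.\tag{10}$$
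The first $i$ legs of $\pi$ give the upper bound. The remaining legs give $G\le G_i(\pi_i)+\bar s_m-\bar s_i+2Mc_u/D$. By (9) and regularity, $G\ge\bar s_m-O(c_u/M^{16})$, which yields the lower bound.

By (8), we may assume that $\ell^*_0(\pi)-|\tilde\Delta|>3c_u/M$. Both $\ell^*_0(\pi)$ and $G$ equal $\bar s_m\pm O(c_u/M^{16})$, and $\bar s_m\le c_u/4$. Thus $|\tilde\Delta|+c_u/M\le G\le c_u$. It follows that $\lambda=\tilde\Delta/G$ is defined and $|\lambda|\le1-1/M$.

Let $\mathbf s=(\bar s_m,\bar\Delta_m)$, and let $h$ be the distance from $(\bar s_i,\bar\Delta_i)$ to the line spanned by $\mathbf s$. Any path from $0$ to $\mathbf s$ through that point has length at least $(|\mathbf s|_2^2+4h^2)^{1/2}$. Therefore
$$4h^2\le\mathrm{bend}_u\,(2|\mathbf s|_2+\mathrm{bend}_u),$$
so $h=O(c_u/M^8)$. The slope $\lambda^*=\bar\Delta_m/\bar s_m$ lies in $[-1,1]$, which gives $|\bar\Delta_i-\lambda^*\bar s_i|\le\sqrt2h$. Moreover,
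$$|\lambda-\lambda^*|\,\bar s_i\le|\lambda\bar s_m-\bar\Delta_m|\le|\bar s_m-G|+|\tilde\Delta-\bar\Delta_m|=O(c_u/M^{16}).$$
Since $\pi_i-\pi_0-o_i=\bar\Delta_i\pm2c_u/D$, these bounds and (10) imply $|r_i(\pi_i)|=O(c_u/M^8)$.

As $G_i$ is $1$-Lipschitz, we have $|r_i(x)-r_i(x')|\ge|x-x'|/M$. The point $y_i$ minimizes $|r_i|$, so $|y_i-\pi_i|=O(c_u/M^7)$. Consequently, the seed length of $y$ is at most $c_u$, the band exists, and it contains $\pi$.

For the $i$-th child $x$, we also get $\sigma_{x,c_u}(y_{i-1},y_i)=s_x\pm O(c_u/M^7)$. Hence $s_x\le2a_i$, and either $a_i=c_u/(4M)$ or $a_i\le2s_x$. In both cases, $a_i\le c_x\le32a_i$. Thus (7) applies with $\mathcal C=\mathcal C_i$, and Lemma B.6 gives $\mathrm{loss}_u\le3c_u/M$. ∎

### B.4 Multilevel Sampling

Keep the seed fixed, and give each node $x$ a fresh uniform number $\xi_x\in(0,1)$. We define estimates $\hat V_{t,j}\in[0,c]$ of $V_t$ for *accuracy levels* $j\ge0$. For $t=0$ and at terminal pairs, $\hat V_{t,j}=V_t$. Otherwise, $\hat V_{t,0}=c$.

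In the remaining case, define $\hat U_{t,j}$, $\hat\ell^*_{t,j}$, and $\hat\mu_{t,j}$ as before, with the children's values $\hat V_{\cdot,j}$ in place of $V$. For $j'\in\{j-1,j\}$, put
$$b_{i,j'}=\mathbb E_{\pi\sim\hat\mu_{t,j}}\hat U^{\mathcal C_i}_{t,j'}\big(v_i,(\pi_{i-1},\pi_i)\big),\qquad\theta_i=\min(1,Sa_i/c),$$
$$L=\sum_ib_{i,j-1}+\sum_{i:\ \xi_{v_i}\le\theta_i}\frac{b_{i,j}-b_{i,j-1}}{\theta_i}.$$
Finally, let
$$\hat V_{t,j}=\max\Big(0,\ \min\big(\hat V_{t-1,j},\ \min_\pi\hat\ell^*_{t-1,j}(\pi),\ L\big)\Big),$$
omitting $L$ if there is no band.

**Lemma B.8.** *There is $J=O(d/g^2)$ such that, for every seed and every cell, $|\hat V_{T,J}-V_T|\le c/D$ with probability $1-n^{-\omega(1)}$.*

*Proof.* Since $\sigma_{v_i,c}\le Dc$, only the child cells within distance $Dc$ of a possible leg matter for a given cell. Let $E_{t,j}$ be the maximum of $|\hat V_{t',j}-V_{t'}|/c'$ over these cells, where $c'$ is the scale of the cell and $t'\le t$. This is a maximum of at most $2^\kappa$ variables, for some $\kappa=\Theta(\log D)=\Theta(g^4)$.

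Let $\mathrm{err}(h,t,j)$ be the supremum of the $L^\kappa$-norm of $(\hat V_{t',j}-V_{t'})/c$ over all rounds $t'\le t$ and all cells at heights at most $h$. For a cell at height $h$, the $L^\kappa$-norm of $E_{t,j}$ is then at most $2\,\mathrm{err}(h-1,t,j)$.

We compare $\hat V_{t,j}$ with (5) term by term. The first term inherits the error of round $t-1$. The second has error at most $MDcE_{t-1,j}$. The error of $L$ has three sources.

1. *The distribution.* The exponents defining $\hat\mu_{t,j}$ and $\mu_t$ differ by at most $64\zeta c(T+2)E_{t-1,j}\le DE_{t-1,j}$. The total variation distance is at most twice this bound. So replacing $\mu_t$ changes the expectation of $\ell_t$ by at most $4DcE_{t-1,j}$.
2. *The child values.* We have $|\sum_ib_{i,j}-\mathbb E_{\hat\mu_{t,j}}\ell_t|\le\sum_i32a_iE_{t,j}\le64cE_{t,j}$.
3. *The sample.* Put $E'=E_{t,j}+E_{t,j-1}$, so that $|b_{i,j}-b_{i,j-1}|\le32a_iE'$. Condition on the numbers $\xi$ of all proper descendants of the children. This fixes $E'$ and all $b_{i,j'}$, while the $\xi_{v_i}$ remain independent and uniform. Now $L-\sum_ib_{i,j}$ is a sum of independent mean-zero terms, and those with $\theta_i=1$ vanish. The others are bounded by $32cE'/S$ and have total variance at most $2(32cE')^2/S$. As $\kappa\le\sqrt S$, Fact 2.4 bounds the conditional $L^\kappa$-norm by $O(S^{-1/4})cE'$.

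Thus, for an absolute constant $C\ge1$,
$$\mathrm{err}(h,t,j)\le D^2\,\mathrm{err}(h,t-1,j)+C\,\mathrm{err}(h-1,t,j)+CS^{-1/4}\,\mathrm{err}(h-1,t,j-1).$$
The error is $0$ if $h=0$ or $t=0$, and it is at most $1$ if $j=0$. By induction,
$$\mathrm{err}(h,t,j)\le(3C)^h(3D^2)^tS^{-j/4}.$$
We have $(3D^2)^T\le2^d$ and $\log S=g^2$. Hence some $J=O(d/g^2)$ gives $\mathrm{err}(d,T,J)\le2^{-d}/D$. By Markov's inequality, the failure probability is at most $2^{-\kappa d}=n^{-\Omega(g)}$. ∎

### B.5 Proof of Proposition 3.1

We run passes $r=1,\dots,P$. Pass $r$ uses the seed $z^r$ and fresh numbers $\xi^r_x$ to define the estimates $\hat V^r_{t,j}$. Its *output* at a cell is $\min(c,\hat V^r_{T,J}+c/D)$. The outputs at checkpoints specify $z^{r+1}$.

Let $\mathsf{est}_k$ be the output of pass $P$ at the root, scale $k$, and entry $(0,\|Z\|)$. If this entry is not a cell, then $\mathsf{ed}^w(X,Z)>k$, and we put $\mathsf{est}_k=k$.

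**Gates and Calls.** The gates are the values $H$, $z^r$, and $\hat V^r_{t,j}$ at non-terminal pairs. The index records the kind of value, the numbers $r,t,j$, and the difference $q-p$, where applicable. Values at terminal pairs are computed directly.

Each envelope involves $D^{O(1)}$ nearby cells. Minima over routes are computed by dynamic programming. So are the leg marginals of $\hat\mu$, because the weight of a route is a product over its legs. Hence a gate takes $D^{O(1)}$ time.

A call from scale $c$ to scale $c'$ at a node $x$ has one of four types. The last column bounds the number of such calls in one chain.

| Type | Call | Range of $c'/c$ | Made only if | Per chain |
|---|---|---|---|---|
| 1 | $\hat V^r_{t,j}$ to $\hat V^r_{t,j}$ at a child | $[1/(4M),32]$ | $\xi^r_x\le Sc'/c$ | $d$ |
| 2 | $\hat V^r_{t,j}$ to $\hat V^r_{t,j-1}$ at a child | $[1/(4M),32]$ | no condition | $PJ$ |
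| 3 | $H$ to $H$, $g$ levels down | $[1/D,1]$ | $\xi^0_x\le S_0c'/c$ | $d/g$ |
| 4 | any other call, to the same node or a child | $[1/D,D]$ | no condition | $P(T+R+2)$ |

The condition for type 1 holds because $c'\ge a_i$. To verify the counts, note that $t$ and $j$ never increase within a pass. After at most $T$ calls that decrease $t$, a chain can enter the seed. It then descends fewer than $R$ levels to a checkpoint, where it moves to the preceding pass or to $H$. Since $P(T+R+2)\log D=o(d)$, every chain has length at most $2d$.

**Locality.** By the table, the scales in a chain starting at scale $c$ lie between $c/n^{O(1)}$ and $2^{O(d)}c$. A call from scale $c'$ changes $p-\mathrm{pos}(v)$ by $O(Dc')$. Therefore, every character and net point that can affect a gate lies within $2^{O(d)}c$ of $[p,p+\|v\|]$. All definitions are invariant under translations of the line. Taking $\Gamma=2^{\Theta(dg^2)}=n^{O(1/g)}$ proves locality. It also proves the bounds on scales and on $p-\mathrm{pos}(v)$ in the sparsity property.

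**Sparsity.** Consider *formal chains* starting at the root with scale $k$. They record nodes, scales, kinds of values, and the numbers $r,t,j$, but no points, and they obey all restrictions in the table. Call $c$ $k$-active at $v$ if a formal chain ends at $(v,c)$. This notion depends only on the random numbers on the path to $v$, and not on $Z$.

For a fixed node $v$, we sum $k/c$ over the chains ending at $v$. This ratio is the product of the ratios $c/c'$ of the individual calls. The sampling conditions within a chain concern distinct nodes, so they are independent. For one call of a given type, sum the probability of its condition, multiplied by $c/c'$, over all choices of the callee on the path to $v$. For types 1–4, this gives at most
$$O(S\log M),\qquad 8M,\qquad O(S_0\log D),\qquad D^{O(1)},$$
respectively. There are $2^{O(d)}$ sequences of types. Hence
$$\mathbb E\Big[\sum_{c\ k\text{-active at }v}\frac kc\Big]\le2^{O(d)}(S\log M)^d\,(8M)^{PJ}\,(S_0\log D)^{d/g}\,D^{O(P(T+R))}=2^{O(dg^2)}.$$
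Here we used $PJ=O(d/g)$ and $\log M,\log S_0=O(g^3)$. The bound is at most $\Gamma$ if the constant in the exponent of $\Gamma$ is large enough.

**Accuracy.** Consider a *corrected* process. Whenever (3) fails, it replaces $H$ by $\sum_im_i$. Whenever the conclusion of Lemma B.8 fails, it computes that output from $V_T$ instead of $\hat V_{T,J}$. The independence arguments are unaffected, so each particular correction has probability $n^{-\omega(1)}$. Even if all sampling conditions are ignored, the bounds on scales and positions leave only $n^{O(1)}$ gates that can affect $\mathsf{est}_k$. So the corrected and the actual process give the same $\mathsf{est}_k$ with probability $1-n^{-\omega(1)}$.

In the corrected process, $z^1$ is $A_1$-accurate at checkpoints for $A_1=M^{g+21}$, by Lemma B.5. Suppose that $z^r$ is $A_r$-accurate there. By Lemma B.4, it is $2A_r$-accurate everywhere. By (6), each output of pass $r$ is at least $\min(F_v(e),c)$. By Lemma B.7, it is at most $F_v(e)+O(c/\sqrt M)$ whenever $F_v(e)\le c/(64A_r)$.

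Lemma B.3, with $\alpha=128A_r$ and $\beta=1$, shows that $z^{r+1}$ is $(1+O(A_r/\sqrt M))$-accurate at checkpoints. We may therefore take $A_{r+1}=\max(2,A_r/M^{1/3})$, which gives $A_P=2$. By Lemma 2.1, the two bounds on the output of pass $P$ at the root are exactly (1). ∎
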